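\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ObsDiam}{ObsDiam}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ext}{{\textstyle\bigwedge}}

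\begin{document}

\title[Concentration of locally symmetric spaces]
{Concentration and phase transition property of locally symmetric
spaces of noncompact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a noncompact counterpart of the concentration theorems of L\'evy
and Gromov--Milman. Every finite-volume quotient of an $m$-dimensional
irreducible symmetric space of noncompact type and rank at least two
satisfies a modified logarithmic Sobolev inequality with constant $C/m$,
where $C$ is universal, and hence a two-level concentration inequality.
For $SL_n(\R)$ we find the asymptotically optimal Gaussian constant and the
optimal range of the inequality. We also prove that every sequence of such
quotients has the phase transition property. For the space of
$n$-dimensional lattices we determine the observable diameter in all Schatten
metrics, up to a universal factor.
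\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

L\'evy's inequality says that a $1$-Lipschitz function on the unit sphere
$S^m$ deviates from its mean by $t$ with probability at most $2e^{-cmt^2}$.
Gromov and Milman \cite{GM} obtained Gaussian concentration for the compact
classical groups from their positive Ricci curvature. These examples are
at the origin of Gromov's theory of convergence of mm-spaces (metric measure
spaces) and of its limit objects, the pyramids \cite[\S3$\frac12$]{Gr}.

Ozawa and Shioya \cite{OS} introduced the \emph{phase transition property}
of a sequence of mm-spaces: below one critical scale the sequence
concentrates to a point, and above it the sequence dissipates.
They gave a criterion in terms of the observable diameter, verified it for
spheres, projective spaces, classical groups and Stiefel manifolds, and
suggested that highly symmetric spaces should have the property in general.
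The limit at the critical scale is now known to be Gaussian for spheres
\cite{Sh} and for $SO(n)$, $SU(n)$ and $Sp(n)$ \cite{CSUY}.
All of these spaces are compact and nonnegatively curved. (The abstract of
\cite{OS} mentions noncompact type, but its examples are compact.)
In negative curvature, Yokota \cite{Yo} has studied hyperbolic spaces with
radial probability measures.

Here we treat the canonical mm-spaces of noncompact type, the locally
symmetric spaces of finite volume. By a \emph{higher rank space} we mean
a quotient $M=\Gamma\backslash X$, where $X$ is an irreducible symmetric
space of noncompact type of rank $r\ge2$, and $\Gamma$ is a lattice in the
identity component of its isometry group. We allow torsion and cusps.
We write $m=\dim X$, and $\mu$ for the normalized volume of $M$.
Unless another metric is specified, the minimum of the sectional curvature
is $-1$.

The Ricci curvature of $M$ is negative, and its diameter may be arbitrarily
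large or infinite. The classical source of concentration is Kazhdan's
property (T). It gives a spectral gap, and so an exponential tail bound by
\cite{GM}. Because of the cusps, L\'evy's inequality is false in general.
We show that it nevertheless holds in a range governed by a second norm of
the gradient. For a tangent vector $v$, let $|v|_\infty$ be the square root
of the norm of the Jacobi operator of $v$. Then
\begin{equation}\label{eq:norms}
|v|_\infty\le|v|\le\sqrt{8r}\,|v|_\infty .
\end{equation}
For the classical spaces, $|v|$ and $|v|_\infty$ are comparable to the
Hilbert--Schmidt norm and the operator norm of a matrix.
Put $\Ent(w):=\int w\log w\,d\mu-\int w\,d\mu\,\log\int w\,d\mu$.

\begin{thm}[Two-level concentration]\label{thm:main}
There is a universal constant $C$ for which the following {\rm(1)} and
{\rm(2)} hold on every higher rank space $M$.
\begin{enumerate}
\item If $f$ is a bounded Lipschitz function with
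$|\nabla f|_\infty\le\sqrt m/C$, then
\[
\Ent(e^f)\le\frac Cm\int|\nabla f|^2e^f\,d\mu .
\]
\item If $f$ is a Lipschitz function with $|\nabla f|\le a$ and
$|\nabla f|_\infty\le b$, then, for all $t>0$,
\[
\mu\Bigl(\Bigl|f-\int f\,d\mu\Bigr|\ge t\Bigr)\le
2\exp\Bigl(-\frac1C\min\Bigl\{\frac{mt^2}{a^2},\frac{\sqrt m\,t}{b}\Bigr\}\Bigr).
\]
\end{enumerate}
\end{thm}

The spectral gap alone gives the exponent $\sqrt m\,t/a$. In (2) the
Gaussian bound persists up to the exponent $a^2/b^2$, which can be of order
$r$, and beyond that point the rate is improved by the factor $a/b$.
Statements (2) and (1) have the form of the inequalities of Talagrand
\cite{Ta} and Bobkov--Ledoux \cite{BL} for products of exponential measures.
Those rest on the product structure, which $M$ does not have.

For $X=SL_n(\R)/SO(n)$ we obtain sharp constants. Here tangent vectors are
traceless symmetric matrices. We use the \emph{trace metric}
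$|A|^2=\tr A^2$ and write $\|A\|$ for the operator norm.

\begin{thm}[Sharp constants]\label{thm:sharp}
Let $0<\beta<1/2$ and $\varepsilon>0$, and let $n\ge n_0(\beta,\varepsilon)$.
For every lattice $\Gamma\subset SL_n(\R)$ and every bounded Lipschitz
function $f$ on $\Gamma\backslash SL_n(\R)/SO(n)$ with
$\|\nabla f\|\le\beta n$, we have
\[
\Ent(e^f)\le\frac{2+\varepsilon}{(1-\beta)(1-2\beta)\,n^2}
\int|\nabla f|^2e^f\,d\mu .
\]
For $\Gamma=SL_n(\Z)$, no constant smaller than $2/n^2$ works for any
$\beta>0$, and if $n$ is even, no finite constant works for $\beta=1/2$.
\end{thm}

The next theorem confirms the expectation of \cite{OS} for all higher rank
spaces. Nothing is assumed about the groups, the lattices or the dimensions.

\begin{thm}[Phase transition]\label{thm:phase}
Every sequence $\{M_n\}$ of higher rank spaces has the phase transition
property, with a critical scale order $c_n\ge\sqrt{\dim M_n}$.
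Every sequence of closed connected Riemannian manifolds of positive dimension
and nonnegative Ricci curvature also has the phase transition property.
\end{thm}

We apply Theorem \ref{thm:main} to the space
\[
\cL_n:=SL_n(\Z)\backslash SL_n(\R)/SO(n)
\]
of lattices of covolume one in $\R^n$ up to rotation. For $1\le p\le\infty$,
the Schatten norm $\|\cdot\|_p$ defines a Finsler distance $d_p$ on $\cL_n$
and its covers. The distance between the classes of $g$ and $g'$ is the least
$\|S\|_p$, over traceless symmetric $S$, such that $ge^S$ is in the class of
$g'$. Thus $d_2$ is the Riemannian distance. The sign $\asymp$ means equality
up to universal factors.

\begin{thm}[Space of lattices]\label{thm:lattice}
Let $\Gamma_n$ be a subgroup of finite index in $SL_n(\Z)$, and let
$M_n=\Gamma_n\backslash SL_n(\R)/SO(n)$. For all $n\ge3$, $1\le p\le\infty$
and $0<\kappa\le1/2$,
\begin{equation}\label{eq:lattice}
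\ObsDiam((M_n,d_p);-\kappa)\asymp
\frac1n\Bigl(n^{\frac1p-\frac12}\sqrt{\log(1/\kappa)}+\log(1/\kappa)\Bigr).
\end{equation}
For fixed $p$, the sequence $\{(M_n,d_p)\}$ has the phase transition property
with critical scale order $c_n=n^{\min\{1,\,3/2-1/p\}}$. Every subsequential
weak limit $\cP$ of $(M_n,c_nd_p)$ satisfies, for $0<\kappa<1/2$,
\[
\ObsDiam(\cP;-\kappa)\asymp
\begin{cases}
\sqrt{\log(1/\kappa)}&\text{if } p<2,\\
\log(1/\kappa)&\text{if } p\ge2 .
\end{cases}
\]
\end{thm}

In particular, the Riemannian critical limits are contained in no Gaussian
pyramid, in contrast to the compact case. We do not identify these limits,
nor do we prove that they are unique.

The main new ingredient is a weighted, nonlinear inequality of Matsushima type
(Proposition \ref{prop:key}). Matsushima's method \cite{Ma} bounds
$\int|\nabla^2f|^2$ below by a multiple of $\int|\nabla f|^2$.
The Bakry--\'Emery argument \cite{BE} needs such a bound with the weight $e^f$,
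and integration by parts then produces errors of fourth order in $\nabla f$.
We apply a Weitzenb\"ock formula to the normalized sum of all exterior powers
of the matrix $\nabla f$. Since this is a unit vector, the weight costs
only a term of second order.

In \S\ref{sec:prelim} we collect the known facts that we use.
We establish the weighted inequality in \S\ref{sec:key} and deduce
Theorem \ref{thm:main} and the inequality of Theorem \ref{thm:sharp} in
\S\ref{sec:LS}. Theorem \ref{thm:phase} is proved in \S\ref{sec:phase}, by a
separate argument. In \S\ref{sec:lattice} we prove Theorem \ref{thm:lattice}
and the optimality statements.

\section{Preliminaries}\label{sec:prelim}

The letters $c$ and $C$ denote positive universal constants whose values may
change. Integrals are taken with respect to $\mu$, and bounds on gradients of
Lipschitz functions are meant almost everywhere.

\subsection{Observable diameter and phase transition}

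\begin{defn}[Observable diameter]
For a probability measure $\nu$ on $\R$, let $\diam(\nu;\alpha)$ be the
infimum of the lengths of intervals of measure at least $\alpha$.
For an mm-space $(M,d,\mu)$, let $\ObsDiam(M;-\kappa)$ be the supremum of
$\diam(f_*\mu;1-\kappa)$ over all $1$-Lipschitz functions $f$.
\end{defn}

\begin{defn}[Phase transition property]
A sequence $\{M_n\}$ is a \emph{L\'evy family} if
$\ObsDiam(M_n;-\kappa)\to0$ for all $\kappa>0$. It \emph{$\infty$-dissipates}
if, whenever $\kappa_0,\dots,\kappa_N>0$ have sum less than one, $M_n$
contains sets of measures at least $\kappa_0,\dots,\kappa_N$ whose mutual
distances tend to infinity. It has the \emph{phase transition property}, with
\emph{critical scale order} $c_n$, if the rescaled sequence $\{t_nM_n\}$ is a
L\'evy family when $t_n/c_n\to0$ and $\infty$-dissipates when
$t_n/c_n\to\infty$.
\end{defn}

We refer to \cite{OS} for pyramids. They enter only through part (2) below.

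\begin{thm}[Ozawa--Shioya {\cite[Theorems 1.1 and 1.2]{OS}}]\label{thm:OS}
Let $M_n$ be mm-spaces.
\begin{enumerate}
\item Suppose that $c_n\ObsDiam(M_n;-\kappa)$ is bounded away from $0$ and
$\infty$ for each $\kappa\in(0,1)$. Then $\{M_n\}$ has the phase transition
property with critical scale order $c_n$.
\item If $M_n$ converges weakly to a pyramid $\cP$, then
\[
\ObsDiam(\cP;-\kappa)=\lim_{\varepsilon\to0+}\liminf_{n\to\infty}
\ObsDiam(M_n;-(\kappa+\varepsilon)).
\]
\end{enumerate}
\end{thm}

\subsection{Symmetric spaces}\label{ssec:sym}

See \cite{He} for the facts in this subsection. Write $X=G/K$ and
$\fg=\fk\oplus\fp$, and let $\fa\subset\fp$ be maximal abelian. The group $K$
acts irreducibly on $\fp$, so $X$ is Einstein. We write $\Ric=-R$.
For $v\in\fa$ we have
\[
|v|_\infty=\max_\alpha|\alpha(v)|,\qquad R|v|^2=\sum_{\alpha>0}\alpha(v)^2,
\]
where $\alpha$ runs over the restricted roots, counted with multiplicity.
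There are $m-r\ge m/2$ positive roots, and in our normalization
$1/2\le|\alpha|\le1$. Taking the trace over $\fa$ gives
\begin{equation}\label{eq:Ric}
\frac m{8r}\le R\le\frac mr,
\end{equation}
and \eqref{eq:norms} follows.

Functions on $M$ are right $K$-invariant functions on $Y:=\Gamma\backslash G$,
whose invariant probability measure we also call $\mu$. An element $U\in\fg$
acts by $Uu(y)=\frac d{dt}u(y\exp tU)|_{t=0}$. Let $\cA$ be the class of smooth
functions on $Y$, scalar or vector valued, which are bounded together with all
their iterated derivatives of this kind. We have $\int Uu=0$ for $u\in\cA$,
so integration by parts is valid in $\cA$.

Fix an orthonormal basis $X_1,\dots,X_m$ of $\fp$. A vector field on $M$ is a
map $A:Y\to\fp$ with $A(yk)=\mathrm{Ad}(k)^{-1}A(y)$. Its covariant derivative
satisfies $|\nabla A|^2=\sum_i|X_iA|^2$.

If $r\ge9$, then $X$ is classical. We may take for $G$ the identity component
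of one of
\begin{gather*}
SL_n(\mathbb F)\ (\mathbb F=\R,\C,\mathbb H),\quad SO(p,q),\quad SU(p,q),
\quad Sp(p,q),\\
Sp_{2n}(\R),\quad Sp_{2n}(\C),\quad SO_n(\C),\quad SO^*(2n).
\end{gather*}
Regard the defining representation as a real space $\R^N$. Then
$G\subset SL_N(\R)$ is closed under transposition, and $\fk$ and $\fp$ consist
of the skew and the symmetric matrices in $\fg$. We call this the
\emph{matrix model}, and we include $SL_n(\R)$ for all $n\ge3$. In the matrix
model we use the trace metric $\langle A,B\rangle=\tr(AB^T)$.

For $SL_n(\mathbb F)$, the eigenvalues of $A\in\fa$ are numbers $x_i$ with sum
zero, each repeated at most four times, and the roots are $x_i-x_j$.
In the other cases the eigenvalues are $\pm x_1,\dots,\pm x_r$, each repeated
at most four times, and possibly zeros. The roots are $\pm x_i\pm x_j$ and
possibly $\pm x_i$, $\pm2x_i$. Hence
\begin{equation}\label{eq:model}
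\|A\|\le|A|_\infty\le2\|A\|,\qquad|A|^2\le8r\|A\|^2\qquad(A\in\fp).
\end{equation}
The longest root has squared length in $[1/2,2]$, so the trace metric and the
normalized metric agree up to a factor of at most two. The Killing form is
$2R$ times the trace form, where, in the order of the list,
\[
2R=2n,\ \ p+q-2,\ \ p+q,\ \ p+q+1,\ \ 2n+2,\ \ 2n+2,\ \ n-2,\ \ n-1 .
\]
In the matrix model we therefore have
\begin{equation}\label{eq:Rmodel}
N/10\le R\le2m/r .
\end{equation}

\subsection{Heat semigroup}

Let $P_t=e^{t\Delta}$. If $w$ is bounded, then $P_tw\in\cA$ for $t>0$, with
bounds locally uniform in $t$. This follows from interior parabolic estimates
on the homogeneous space $X$.

For a bounded Lipschitz function $w$ with $\inf w>0$, put $w_t=P_tw$ and
$\cI(w)=\int|\nabla w|^2/w$. The function $\cI(w_t)$ is continuous on
$[0,\infty)$, and we have the usual identities (see \cite{BGL})
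\begin{align}
\frac d{dt}\int\Phi(w_t)&=-\int\Phi''(w_t)|\nabla w_t|^2
\qquad(\Phi\in C^{1,1}_{\mathrm{loc}}),\label{eq:dPhi}\\
\frac d{dt}\cI(w_t)&=-2\int|\nabla^2\log w_t|^2w_t+2R\,\cI(w_t).\label{eq:dI}
\end{align}
Since $X$ is Einstein, $\nabla P_tw$ is $e^{Rt}$ times the expectation of the
parallel transport of $\nabla w$ along Brownian paths. In the matrix model,
parallel transport acts by conjugation by elements of $K$. So
$\|\nabla P_tw\|\le e^{Rt}P_t\|\nabla w\|$, and consequently
\begin{equation}\label{eq:grad}
\sup\|\nabla\log w_t\|\le e^{Rt}\sup\|\nabla\log w\| .
\end{equation}

We also use Hamilton's estimate (\cite{Ha}, and \cite{Ko} for complete
manifolds). If $\Ric\ge-R$ with $R\ge0$, and if $0\le w\le1$ is not almost
everywhere zero, then $u=P_tw$ satisfies
\begin{equation}\label{eq:Ham}
|\nabla\log u|^2\le(t^{-1}+2R)\log(1/u).
\end{equation}
In particular, $u$ and $\sqrt{\log(1/u)}$ are both
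$(t^{-1}+2R)^{1/2}$-Lipschitz.

\subsection{Spectral gap}

Let $\lambda_1$ be the best constant in the Poincar\'e inequality
$\lambda_1\Var(f)\le\int|\nabla f|^2$.

\begin{thm}[Bobkov--Ledoux {\cite[Theorem 3.1]{BL}}]\label{thm:BL}
Let $0<s<2$. Every bounded Lipschitz function with
$|\nabla f|\le s\sqrt{\lambda_1}$ satisfies
$\Ent(e^f)\le C(s)\lambda_1^{-1}\cI(e^f)$, where $C(s)$ depends only on $s$.
\end{thm}

\begin{lem}[Herbst's argument, see {\cite[Chapter 5]{Le}}]\label{lem:Herbst}
Let $|\nabla f|\le a$. Suppose that $\Ent(e^{sg})\le D\,\cI(e^{sg})$ for all
$|s|\le s_0$ and all bounded truncations $g$ of $f$. Then $f$ is integrable,
$\int e^{s(f-\int f)}\le e^{Da^2s^2}$ for $|s|\le s_0$, and
\[
\mu\Bigl(\Bigl|f-\int f\Bigr|\ge t\Bigr)\le
2\exp\Bigl(-\min\Bigl\{\frac{t^2}{4Da^2},\frac{s_0t}2\Bigr\}\Bigr).
\]
\end{lem}

The next lemma is the standard deduction of a spectral gap from property (T),
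with the dependence on the dimension recorded.

\begin{lem}\label{lem:gap}
Every higher rank space satisfies $\lambda_1\ge cm$.
\end{lem}

\begin{proof}
Take $G$ to be the adjoint group, with Cartan involution $\vartheta$.
Extend the metric to $\fg$ as a multiple of $-B(\cdot,\vartheta\,\cdot)$, where
$B$ is the Killing form. Choose adjacent simple restricted roots
$\alpha_1,\alpha_2$ and root vectors $e_i$ with $|e_i|^2=2/|\alpha_i|^2\le8$.
The elements $e_i$ and $f_i=-\vartheta e_i$ satisfy Serre's relations, so they
are Chevalley generators of a split simple algebra of rank two. The
corresponding subgroup $G'$ is a quotient of $SL_3(\R)$, $Sp_4(\R)$ or the
split group $G_2$.

These three groups have property (T) \cite{BHV}. In each of them, a compact
Kazhdan set consists of products of a bounded number of elements $\exp te_i$,
$\exp tf_i$ with $|t|\le1$. By Moore's ergodicity theorem \cite[\S2.2]{Zi},
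the only $G'$-invariant vectors in $L^2(Y)$ are the constants. Hence every
$u\in\cA$ of mean zero satisfies
\[
c\|u\|_2\le\max\{\|Uu\|_2\mid U=e_1,e_2,f_1,f_2\}.
\]
Let $u$ be $K$-invariant. Then $Uu$ depends only on the $\fp$-component
$U_\fp$, and Schur's lemma gives
$\|Uu\|_2^2=m^{-1}|U_\fp|^2\int|\nabla u|^2$. This is the Poincar\'e inequality
for $u$. The general case follows by approximation with $P_t$.
\end{proof}

\section{Weighted Matsushima Inequality}\label{sec:key}

Throughout this section we work in the matrix model.
Put $Z_{ij}=[X_i,X_j]\in\fk$. For $Z\in\fk$ we have
\begin{equation}\label{eq:skew}
\langle Z,Z_{ij}\rangle=-\langle[Z,X_i],X_j\rangle .
\end{equation}

\begin{defn}[$\Theta$]
We define the number $\Theta$ by
\[
\sum_{i,j}|[Z_{ij},A]|^2=4\Theta|A|^2\qquad(A\in\fp).
\]
This is possible because the left side is a $K$-invariant quadratic form.
\end{defn}

\begin{lem}\label{lem:Theta}
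We have $\Theta\ge m/200$ and $\Theta/R\ge r/400$.
For $SL_n(\R)$ we have $R=n$ and $\Theta=n(n+2)/4$.
\end{lem}

\begin{proof}
Consider the operator $J=\sum_{i,j}\langle\,\cdot\,,Z_{ij}\rangle Z_{ij}$ on
$\fk$. Its trace is $\sum|Z_{ij}|^2=mR$. By \eqref{eq:skew},
\[
\tr J^2=\sum_{i,j,k,l}\langle Z_{ij},Z_{kl}\rangle^2
=\sum_{i,j,k}|[Z_{ij},X_k]|^2=4\Theta m .
\]
The Cauchy--Schwarz inequality gives $\Theta\ge mR^2/(4\dim\fk)$.
Since $\dim\fk\le N^2/2$, the first two claims follow from \eqref{eq:Rmodel}.
For $SL_n(\R)$ the symmetric operator $J$ commutes with $O(n)$, so it is scalar
and equality holds. It remains to insert $m=(n-1)(n+2)/2$ and
$\dim\fk=n(n-1)/2$.
\end{proof}

Let $W=\End(\ext\R^N)$ with the Hilbert--Schmidt inner product. For a matrix
$A$, let $\ext A=\bigoplus_{j=0}^N\ext^jA\in W$. The group $K$ acts
orthogonally on $W$ by $\tau(k)w=(\ext k)w(\ext k)^{-1}$.

The identity in the following proof is the Weitzenb\"ock formula attached to
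the conformal weight operator, for which see \cite{SW}. What matters for us
is that the constant $4$ is the same for all exterior degrees.

\begin{lem}\label{lem:Weitz}
If $u:Y\to W$ belongs to $\cA$ and $u(yk)=\tau(k)^{-1}u(y)$, then
\[
\sum_{i,j}\int|\tau(Z_{ij})u|^2\le4\sum_i\int|X_iu|^2 .
\]
\end{lem}

\begin{proof}
We integrate by parts, antisymmetrize in $i$ and $j$, and use
$Zu=-\tau(Z)u$ for $Z\in\fk$:
\begin{align*}
\sum_{i,j}\int\langle\tau(Z_{ij})X_iu,X_ju\rangle
&=-\sum_{i,j}\int\langle\tau(Z_{ij})X_jX_iu,u\rangle\\
&=\frac12\sum_{i,j}\int\langle\tau(Z_{ij})Z_{ij}u,u\rangle
=\frac12\sum_{i,j}\int|\tau(Z_{ij})u|^2 .
\end{align*}
So it is enough to show that, for all $w_1,\dots,w_m\in W$,
\begin{equation}\label{eq:alg}
\sum_{i,j}\langle\tau(Z_{ij})w_i,w_j\rangle\le2\sum_i|w_i|^2 .
\end{equation}

Let $\{Z_a\}$ be an orthonormal basis of $\fk$. By \eqref{eq:skew}, the left
side of \eqref{eq:alg} equals $\langle B\xi,\xi\rangle$, where
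$\xi=\sum X_i\otimes w_i$ and
\[
B=-\sum_a\ad Z_a\otimes\tau(Z_a)
=\tfrac12\bigl(\mathrm{Cas}_{\fp\otimes W}-\mathrm{Cas}_\fp\otimes1
-1\otimes\mathrm{Cas}_W\bigr).
\]
Here $\mathrm{Cas}=-\sum Z_a^2\ge0$ is the Casimir operator of $K$.
Complexify $\fp$ and $W$, and decompose them orthogonally into irreducible
representations. On the tensor product of two irreducible representations, the
largest eigenvalue of $\mathrm{Cas}$ is attained at the product of the highest
weight vectors. Thus the largest eigenvalue of $B$ is attained at some
$E\otimes w$ with unit vectors $E\in\fp_\C$ and $w\in W_\C$, and it equals
\[
\sum_{i,j}E_i\bar E_j\langle\tau(Z_{ij})w,w\rangle=\langle\tau(H)w,w\rangle,
\qquad H=[E,\bar E].
\]
Since $E$ is a symmetric matrix, $H=EE^*-E^*E$. This is a Hermitian matrix of
trace norm at most $2$. Every eigenvalue of $\tau(H)$ is a difference of two
partial sums of eigenvalues of $H$, so it is at most $2$.
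This proves \eqref{eq:alg}.
\end{proof}

\begin{defn}[$\Omega$]
For a real symmetric $N\times N$ matrix $A$, we put
\[
\Omega(A):=\det(1+A^2)^{-1/2}\,\ext A\in W .
\]
This is the normalized Pl\"ucker vector of the graph of $A$.
\end{defn}

\begin{lem}\label{lem:Omega}
We have $|\Omega(A)|=1$ and $\Omega(kAk^{-1})=\tau(k)\Omega(A)$.
For every symmetric matrix $H$,
\[
\frac{|H|}{1+\|A\|^2}\le|d\Omega_A(H)|\le|H| .
\]
\end{lem}

\begin{proof}
Equivariance is clear. For symmetric $A$ and $A'$,
\[
\langle\ext A,\ext A'\rangle=\tr\ext(AA')=\det(1+AA'),
\]
so $|\Omega|=1$, and $d\Omega$ is orthogonal to $\Omega$. Put $F=(1+A^2)^{-1}$.
With derivatives taken at $s=t=0$, we find
\begin{align*}
|d\Omega_A(H)|^2
&=\partial_s\partial_t\log\langle\Omega(A+sH),\Omega(A+tH)\rangle\\
&=\partial_s\partial_t\log\det\bigl(1+(A+sH)(A+tH)\bigr)\\
&=\tr(FH^2)-\tr(FHAFAH)=\tr(FHFH).
\end{align*}
If $A$ is diagonal with entries $a_i$, the last expression is
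$\sum_{i,j}H_{ij}^2(1+a_i^2)^{-1}(1+a_j^2)^{-1}$, and both bounds follow.
\end{proof}

\begin{prop}[Weighted Matsushima inequality]\label{prop:key}
For every function $h\in\cA$ and every vector field $A\in\cA$ on $M$,
\[
\Theta\int\frac{h^2|A|^2}{(1+\|A\|^2)^2}\le\int|\nabla h|^2+\int h^2|\nabla A|^2 .
\]
Moreover, $\lambda_1\ge\Theta-R$.
\end{prop}

\begin{proof}
Let $u=h\,\Omega(A)$. The two terms of
$X_iu=(X_ih)\Omega(A)+h\,d\Omega_A(X_iA)$ are orthogonal. So Lemma
\ref{lem:Omega} gives
\[
\sum_i|X_iu|^2\le|\nabla h|^2+h^2|\nabla A|^2 .
\]
By equivariance, $\tau(Z)\Omega(A)=d\Omega_A([Z,A])$, and the same lemma gives
\[
\sum_{i,j}|\tau(Z_{ij})u|^2\ge\frac{4\Theta h^2|A|^2}{(1+\|A\|^2)^2}.
\]
Lemma \ref{lem:Weitz} now yields the inequality.

Take $h=1$ and $A=\theta\nabla f$ with $f\in\cA$, and let $\theta\to0$.
With Bochner's formula we get
\[
\int(\Delta f)^2=\int|\nabla^2f|^2-R\int|\nabla f|^2
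\ge(\Theta-R)\int|\nabla f|^2 .
\]
By density this holds for all $f\in P_1L^2(M)$. So $-\Delta$ has no spectrum
in $(0,\Theta-R)$, and its kernel consists of the constants.
\end{proof}

\section{Modified Logarithmic Sobolev Inequality}\label{sec:LS}

We continue in the matrix model. Fix $0<\beta<1/2$ and $T>0$, and put
\[
b=2\beta\sqrt\Theta,\qquad
\sigma=(1-\beta)(1-2\beta)\Theta-R,\qquad q=8r\Theta/\sigma .
\]
Up to and including Proposition \ref{prop:LS}, we assume that
\begin{equation}\label{eq:assume}
\sigma>0\quad\text{and}\quad qe^{-2\sigma T}\le1/2 .
\end{equation}
Note that $q\ge1$ and $\lambda_1\ge\sigma$.

\begin{lem}\label{lem:decay}
If $\log w$ is bounded and Lipschitz with $\|\nabla\log w\|\le e^{-RT}b$, then
\[
\cI(w_t)\le e^{-2\sigma t}\,\cI(w)\qquad\text{for }0\le t\le T .
\]
\end{lem}

\begin{proof}
Let $0<t\le T$. By \eqref{eq:grad}, $\|\nabla\log w_t\|\le b$.
Apply Proposition \ref{prop:key} to
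\[
h=\sqrt{w_t},\qquad A=\theta\nabla\log w_t,\qquad
\theta^{-2}=4\beta(1-\beta)\Theta .
\]
We have $1+\|A\|^2\le(1-\beta)^{-1}$ and $\int|\nabla h|^2=\cI(w_t)/4$.
Dividing by $\theta^2$, we obtain
\[
\int|\nabla^2\log w_t|^2w_t
\ge\bigl((1-\beta)^2-\beta(1-\beta)\bigr)\Theta\,\cI(w_t)=(\sigma+R)\,\cI(w_t).
\]
By \eqref{eq:dI}, $\frac d{dt}\cI(w_t)\le-2\sigma\,\cI(w_t)$.
\end{proof}

We cannot let $T$ tend to infinity, because the bound \eqref{eq:grad} grows.
To control the entropy left at time $T$, we first prove the inequality with a
loss of a factor $q$.

\begin{lem}\label{lem:crude}
If $f$ is bounded and Lipschitz with $\|\nabla f\|\le e^{-RT}b$, then
\[
\Ent(e^f)\le Cq\sigma^{-1}\cI(e^f).
\]
\end{lem}

\begin{proof}
We may assume that $\rho=e^f$ has integral one. Let $L=2q$ and $s\ge1$, and put
$w=\max\{\rho,e^s\}$. Lemma \ref{lem:decay} applies to $w$.
By \eqref{eq:model} we have $|\nabla f|^2\le8rb^2\le q\sigma$, so that
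\[
\cI(w)\le q\sigma\int_{\{f>s\}}\rho .
\]
Let $\Phi$ be the convex $C^1$ function which vanishes for $x\le4e^s$,
satisfies $\Phi''(x)=1/(Lx)$ for $4e^s<x<4e^{s+L}$, and is affine afterwards.
Then
\[
(x-4e^{s+L})_+\le\Phi(x)\le(x-4e^s)_+ .
\]
The mean $z$ of $\sqrt{w_T}$ satisfies $z^2\le\int w\le2e^s$. Hence
$(x-4e^s)_+\le2(\sqrt x-z)^2$ for $x\ge0$, and the Poincar\'e inequality gives
$\int\Phi(w_T)\le\cI(w_T)/(2\sigma)$.
Using \eqref{eq:dPhi}, Lemma \ref{lem:decay} and \eqref{eq:assume}, we get
\begin{align*}
\int(\rho-4e^{s+L})_+
&\le\int\Phi(w)\le\int\Phi(w_T)+\frac1L\int_0^T\cI(w_t)\,dt\\
&\le\Bigl(e^{-2\sigma T}+\frac1L\Bigr)\frac{\cI(w)}{2\sigma}
\le\frac12\int_{\{f>s\}}\rho .
\end{align*}

We integrate this over $s\ge1$. Since
$\int_1^\infty(\rho-4e^{s+L})_+\,ds\ge\rho\,(f-L-4)_+$, the result is
\[
\int\rho\,(f-L-4)_+\le\frac12\int\rho\,(f-1)_+ .
\]
As $(f-1)_+\le(f-L-4)_++(L+3)1_{\{f>1\}}$, it follows that
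\[
\int\rho\,(f-1)_+\le2(L+3)\int_{\{f>1\}}\rho .
\]
We have the pointwise bounds
\[
\rho1_{\{f>1\}}\le C(\sqrt\rho-1)^2,\qquad
\rho f-\rho+1\le\rho\,(f-1)_++C(\sqrt\rho-1)^2 .
\]
Therefore $\Ent(\rho)\le Cq\int(\sqrt\rho-1)^2$. Finally, since
$\int\sqrt\rho\le1$,
\[
\int(\sqrt\rho-1)^2=2-2\int\sqrt\rho\le2\Var(\sqrt\rho)
\le\frac{\cI(\rho)}{2\sigma}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:LS}
If $f$ is bounded and Lipschitz with $\|\nabla f\|\le e^{-2RT}b$, then
\[
\Ent(e^f)\le\frac{1+Cqe^{-2\sigma T}}{2\sigma}\int|\nabla f|^2e^f .
\]
\end{prop}

\begin{proof}
Put $w=e^f$. By \eqref{eq:dPhi},
$\Ent(w)=\int_0^T\cI(w_t)\,dt+\Ent(w_T)$.
By \eqref{eq:grad}, Lemma \ref{lem:crude} applies to $\log w_T$, so
$\Ent(w_T)\le Cq\sigma^{-1}\cI(w_T)$. Now apply Lemma \ref{lem:decay} to both
terms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $r_0$ be a large universal constant, and suppose first that $r\ge r_0$.
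In the matrix model take $\beta=1/4$ and $T=1/R$. By Lemma \ref{lem:Theta},
\[
\sigma=\tfrac38\Theta-R\ge\tfrac14\Theta\ge\frac m{800},\qquad
q\le32r,\qquad\sigma T\ge\frac r{1600}.
\]
So \eqref{eq:assume} holds. Proposition \ref{prop:LS} gives
$\Ent(e^f)\le Cm^{-1}\cI(e^f)$ whenever $\|\nabla f\|\le c\sqrt m$.
By \eqref{eq:model} and the comparability of the two metrics, this is (1).

If $r<r_0$, then $|\nabla f|\le\sqrt{8r_0}\,|\nabla f|_\infty$, and (1) follows
from Theorem \ref{thm:BL} and Lemma \ref{lem:gap}.

Part (2) follows from (1) and Lemma \ref{lem:Herbst}, after enlarging $C$.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem \ref{thm:sharp}]
Here $R=n$ and $\Theta=n(n+2)/4$. Take $T=n^{-3/2}$, and use
$\beta e^{2/\sqrt n}$ in place of $\beta$. Then
$e^{-2RT}b=2\beta\sqrt\Theta\ge\beta n$. As $n\to\infty$,
\[
\sigma=(1+o(1))(1-\beta)(1-2\beta)\,n^2/4 .
\]
So $q=O(n)$, while $\sigma T$ is of order $\sqrt n$. Hence
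$qe^{-2\sigma T}\to0$, and Proposition \ref{prop:LS} gives the inequality.
\end{proof}

\section{Phase Transition Property}\label{sec:phase}

In this section $M$ is a higher rank space or a closed connected Riemannian
manifold of positive dimension. We assume that, for some $Q\ge0$,
\begin{equation}\label{eq:Q}
\Ric\ge-Q\lambda_1 .
\end{equation}
We have to compare the observable diameters for all $\kappa\in(0,1)$.
That weak concentration improves itself under a Ricci bound is a theme of
E.~Milman \cite{Mi} and Funano--Shioya \cite{FS}. For $\kappa$ close to one
we need in addition a Lipschitz function whose distribution gives little mass
to every short interval.

\begin{defn}[$\delta(M)$]
Let $\delta=\delta(M)$ be the supremum of $\mu(B)\,d(B,B')$ over all nonempty
Borel sets $B,B'\subset M$ with $\mu(B')\ge1/2$.
\end{defn}

A function $\psi$ which vanishes on a set of measure at least $1/2$ satisfies
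\begin{equation}\label{eq:half}
\int\psi^2\le2\Var(\psi)\le\frac2{\lambda_1}\int|\nabla\psi|^2 .
\end{equation}
Applied to truncations of $d(\cdot,B')$, this gives
$0<\delta\le\sqrt{2/\lambda_1}$. If $f$ is $1$-Lipschitz with median $m_f$, the
definition of $\delta$ gives
\begin{equation}\label{eq:median}
\mu(|f-m_f|\ge s)\le2\delta/s\qquad(s>0).
\end{equation}

\begin{prop}\label{prop:phase}
Under \eqref{eq:Q} we have, for every $\kappa\in(0,1)$,
\[
c(\kappa,Q)\,\delta(M)\le\ObsDiam(M;-\kappa)\le4\delta(M)/\kappa,
\]
where $c(\kappa,Q)>0$ depends only on $\kappa$ and $Q$.
\end{prop}

\begin{proof}
The upper bound follows from \eqref{eq:median}. For the lower bound, choose
$B$ and $B'$ with $\mu(B')\ge1/2$ and $\mu(B)\,d(B,B')\ge\delta/2$.
The statement is invariant under scaling, so we may assume that $d(B,B')=1$.
With $\varepsilon=\mu(B)$ we then have $\delta\le2\varepsilon\le1$.
It suffices to bound $\ObsDiam(M;-\kappa)$ below in terms of $\kappa$ and $Q$.

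\emph{Step 1. We have $\Ric\ge-32Q$ and
$\varepsilon\ge\varepsilon_0=\varepsilon_0(Q)>0$.}
Let $\psi=\min\{1,(2d(\cdot,B')-1)_+\}$. Then $\psi=1$ on $B$, $\psi=0$ on
$B'$, and $\mu(\psi>0)\le2\delta\le4\varepsilon$.
So $\int|\nabla\psi|^2\le16\varepsilon$, and \eqref{eq:half} gives
$\lambda_1\le32$. This proves the first claim.

Put $v=P_{1/128}\psi$. By the spectral theorem,
$\|v-\psi\|_2^2\le\frac1{128}\int|\nabla\psi|^2\le\varepsilon/8$.
Also $\int v\le4\varepsilon$. Markov's inequality gives
\[
\mu(v\ge1/2)\ge\varepsilon/2,\qquad\mu(v\le8\varepsilon)\ge1/2 .
\]
The distance between these two sets is therefore at most
$2\delta/\varepsilon\le4$. If $8\varepsilon<1$, then \eqref{eq:Ham} yields
\[
\sqrt{\log(1/8\varepsilon)}-\sqrt{\log2}\le4\sqrt{128+64Q},
\]
which proves the second claim.

\emph{Step 2. For each $\eta>0$ there is $T=T(\eta,Q)$ such that
$\|P_Tw-\int w\|_1\le\eta$ whenever $0\le w\le1$.}
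Let $\lambda>0$. If $\lambda_1\ge\lambda$, the norm is at most $e^{-\lambda T}$.
If $\lambda_1<\lambda$, then by \eqref{eq:Q} and \eqref{eq:Ham} the function
$P_Tw$ is $\ell$-Lipschitz with $\ell=(T^{-1}+2Q\lambda)^{1/2}$.
By \eqref{eq:median} it is within $\sqrt\ell$ of its median outside a set of
measure $2\sqrt\ell$, so the norm is at most $6\sqrt\ell$.
Choose first $\lambda$ small and then $T$ large.

\emph{Step 3. We construct a function $u$ whose gradient is rarely small.}
Let $\gamma=(1-\kappa)/4$. Some open interval in $(0,1)$ of length at least
$\gamma/2$ has measure at most $\gamma$ for the distribution of $d(\cdot,B')$.
Let $w$ be the continuous function of $d(\cdot,B')$ which rises linearly from
$0$ to $1$ on this interval and is constant on either side.
Then $\varepsilon_0\le\int w\le1/2$. The function $f=w-\int w$ satisfies
\[
|f|\le1,\qquad|\nabla f|\le2/\gamma,\qquad\mu(|f|<\varepsilon_0)\le\gamma .
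\]
Take $T$ from Step 2 for $\eta=\gamma\varepsilon_0^2/2$, and put
$u=\int_0^TP_tf\,dt$. Then $-\Delta u=f-P_Tf$ and $|\Delta u|\le1$.
By \eqref{eq:Ham} and the integrated Bochner formula (applied to $P_tu$, with
$t\to0$),
\[
|\nabla u|\le L:=\int_0^T(t^{-1}+64Q)^{1/2}\,dt,\qquad
\|\nabla^2u\|_2\le L':=(1+32QL^2)^{1/2}.
\]

For $0<s<1$, let $\varphi(x)$ be $1$ for $x\le s^2$, be $\log(s/x)/\log(1/s)$
for $s^2\le x\le s$, and be $0$ for $x\ge s$. Multiply $f=P_Tf-\Delta u$ by
$f\varphi(|\nabla u|)$ and integrate by parts. Since $x\varphi(x)\le s$ and
$x|\varphi'(x)|\le1/\log(1/s)$, we obtain
\[
\int f^2\varphi(|\nabla u|)\le\eta+\frac{2s}\gamma+\frac{L'}{\log(1/s)} .
\]
For a suitable $s=s(\kappa,Q)$ the right side is at most
$\gamma\varepsilon_0^2$. Hence $\mu(|\nabla u|\le s^2)\le2\gamma$.

\emph{Step 4. Conclusion.}
Let $J\subset\R$ be an interval of length $l=\gamma s^4$, and let $\chi$ be the
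primitive of $1_J$ with values in $[0,l]$. Then
\[
\int_{\{u\in J\}}|\nabla u|^2=-\int\chi(u)\Delta u\le l .
\]
So $\mu(u\in J)\le2\gamma+l/s^4=3\gamma<1-\kappa$. Since $u/L$ is
$1$-Lipschitz, we conclude that $\ObsDiam(M;-\kappa)\ge l/L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:phase}]
For higher rank spaces, \eqref{eq:Q} holds with a universal $Q$, by
\eqref{eq:Ric} and Lemma \ref{lem:gap}. For nonnegative Ricci curvature it
holds with $Q=0$. By Proposition \ref{prop:phase} and Theorem \ref{thm:OS}(1),
the sequence has the phase transition property with $c_n=C/\delta(M_n)$.
For higher rank spaces, $\delta\le\sqrt{2/\lambda_1}\le C/\sqrt m$, which gives
the bound on $c_n$.
\end{proof}

\section{Space of Lattices}\label{sec:lattice}

We identify the class of $g\in SL_n(\R)$ with the lattice $L=\Z^ng$ of row
vectors, and we assume that $n\ge3$. The two terms in \eqref{eq:lattice} come
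from two functions: the length of the shortest vector, and a smoothed count of
about $n$ short vectors.

Let $V(L)$ be the volume of a ball whose radius is the length of a shortest
nonzero vector of $L$, divided by $2\zeta(n)$. The function $n^{-1}\log V$ is
$1$-Lipschitz for $d_\infty$, and hence for every $d_p$.

\begin{lem}\label{lem:exp}
We have $\mu(V\le t)\ge t/(1+t)$ for $t>0$. For all $p$ and all
$\kappa\in(0,1)$,
\[
\ObsDiam((\cL_n,d_p);-\kappa)\ge\frac1n\log\Bigl(1+\frac{(1-\kappa)^2}\kappa\Bigr).
\]
\end{lem}

\begin{proof}
Consider the number of pairs $\pm v$ of primitive vectors of $L$ in the
centered ball of volume $2\zeta(n)t$. By the formulas of Siegel \cite{Si} and
Rogers \cite{Ro}, its first two moments are $t$ and $t^2+t$.
The Cauchy--Schwarz inequality gives the first claim. The first moment also
gives $\mu(t_1\le V\le t_2)\le t_2-t_1$.

Suppose that $\mu(t_1\le V\le t_2)\ge1-\kappa$. Then $t_1/(1+t_1)\le\kappa$ and
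$t_2-t_1\ge1-\kappa$. Hence $t_2/t_1\ge1+(1-\kappa)^2/\kappa$, which gives the
second claim.
\end{proof}

The following result is needed only for the lower bound when $p<2$.

\begin{thm}[Klartag \cite{Kl}]\label{thm:Kl}
Let $U\subset\R^n$ be a Borel set of volume at most $cn$ with
$U\cap(-U)=\emptyset$, and let $L$ be a Haar random lattice of covolume one.
The total variation distance between $L\cap U$ and the Poisson process of
intensity one on $U$ is at most $Ce^{-cn}$.
\end{thm}

\begin{lem}\label{lem:Gauss}
There are universal constants $c_0,c_1>0$ such that, for all $p$ and $\kappa$,
\[
\ObsDiam((\cL_n,d_p);-\kappa)\ge
c\,n^{\frac1p-2}\diam(\pi_n;1-\kappa-Ce^{-c_1n}),
\]
where $\pi_n$ is the Poisson distribution with mean $c_0n$.
\end{lem}

\begin{proof}
Let $B$ be the centered ball of volume $2ec_0n$, and let $\varrho$ be its
radius. Choose $c_0\le1/e$ so small that Theorem \ref{thm:Kl} applies to an
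open half $U$ of $B$. For $v\ne0$ put
\[
\hat v=v/|v|,\qquad\varphi(v)=\min\{1,(n\log(\varrho/|v|))_+\}.
\]
Let $F(L)=\frac12\sum_{v\in L\setminus\{0\}}\varphi(v)$, and let $\mathcal E$
be the set of lattices such that
\[
\Bigl\|\sum_{v\in L\cap B\setminus\{0\}}\hat v^T\hat v\Bigr\|\le C_0 .
\]
Both are invariant under rotations.

With probability at least $1-e^{-cn}$, the Poisson process on $U$ has at most
$3n$ points. Up to sign, their directions are independent and uniform on the
sphere. For $3n$ such directions, $\|\sum\hat v^T\hat v\|\le C$ with
probability at least $1-2e^{-n}$ \cite[Theorem 4.6.1]{Ve}. So Theorem
\ref{thm:Kl} gives $\mu(\mathcal E)\ge1-Ce^{-cn}$ for a universal $C_0$.

We claim that, if $S$ is symmetric and $L,Le^S\in\mathcal E$, then
\begin{equation}\label{eq:LipF}
|F(L)-F(Le^S)|\le Cn\|S\|_1 .
\end{equation}
Taking the trace shows that $0\le F\le C_0n$ on $\mathcal E$, which settles the
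case $\|S\|>1$. Let $\|S\|\le1$, and put $S'=(S^2)^{1/2}$.
Then $|\hat ve^S|\ge1/e$ and $-CS'\le e^{2S}-1\le CS'$. Hence
\[
|\varphi(v)-\varphi(ve^S)|\le n\bigl|\log|\hat ve^S|\bigr|
\le Cn\,\hat vS'\hat v^T .
\]
The sum of the right side over $v\in L\cap B\setminus\{0\}$ is at most
$CC_0n\tr S'$. The vectors with $ve^S\in B$ are treated in the same way, using
$Le^S$ and $-S$. All other vectors contribute zero. This proves
\eqref{eq:LipF}.

Since $\|S\|_1\le n^{1-1/p}\|S\|_p$, the restriction of $F$ to $\mathcal E$
extends to a $Cn^{2-1/p}$-Lipschitz function on $(\cL_n,d_p)$. The distribution
of the extension is within $Ce^{-c_1n}$, in total variation, of that of the sum
of $\varphi$ over the Poisson process. In this sum, the points with $\varphi=1$
contribute a variable with law $\pi_n$, independent of the rest. Adding an
independent variable does not decrease the partial diameter, and the lemma
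follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Let $f$ be $1$-Lipschitz for $d_p$. Then $\nabla f$ has dual Schatten norm at
most one, so $\|\nabla f\|\le1$ and $|\nabla f|\le\max\{1,n^{1/p-1/2}\}$.
Since $m\asymp n^2$, Theorem \ref{thm:main}(2) gives the upper bound in
\eqref{eq:lattice}.

The projection $M_n\to\cL_n$ is $1$-Lipschitz and measure preserving, so it
suffices to prove the lower bounds for $\cL_n$. Lemma \ref{lem:exp} supplies
the second term of \eqref{eq:lattice}. If $n$ is bounded or
$\kappa\le e^{-c_1n/2}$, this term dominates the first up to a universal
factor. So let $n$ be large and $e^{-c_1n/2}<\kappa\le1/2$, where we may assume
$c_1\le1$.

By Stirling's formula, $\pi_n(\{j\})\le Cn^{-1/2}$ for all $j$, and
\[
\pi_n(\{j\})\ge cn^{-1/2}e^{-C(j-c_0n)^2/n}\qquad\text{for }|j-c_0n|\le c_0n/2 .
\]
Hence, for large $n$,
\begin{align}
\diam(\pi_n;1-\kappa')&\ge c(1-\kappa')\sqrt n-1&&(0<\kappa'<1),
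\label{eq:Poi1}\\
\diam(\pi_n;1-\kappa')&\ge c\sqrt{n\log(1/\kappa')}
&&(e^{-n}\le\kappa'\le3/4).\label{eq:Poi2}
\end{align}
Lemma \ref{lem:Gauss} and \eqref{eq:Poi2} with $\kappa'=3\kappa/2$ supply the
first term of \eqref{eq:lattice}.

Now fix $p$ and $\kappa\in(0,1)$. By \eqref{eq:lattice} and monotonicity in
$\kappa$, the sequence $c_n\ObsDiam((M_n,d_p);-\kappa)$ is bounded.
It is bounded away from zero by Lemma \ref{lem:exp}, together with Lemma
\ref{lem:Gauss} and \eqref{eq:Poi1} if $p<2$. Theorem \ref{thm:OS}(1) gives the
phase transition property. Finally, multiply \eqref{eq:lattice} by $c_n$ and
let $n\to\infty$. Theorem \ref{thm:OS}(2) gives the formula for $\cP$.
\end{proof}

\begin{proof}[Proof of the optimality in Theorem \ref{thm:sharp}]
The function $h=-n^{-1}\log V$ is $1$-Lipschitz on $\cL_n$, and
$\int e^{nh}=\infty$ by Lemma \ref{lem:exp}. By Theorem \ref{thm:BL} and Lemma
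\ref{lem:Herbst}, this forces $\lambda_1\le n^2/4$.
Suppose that $\Ent(e^f)\le D\,\cI(e^f)$ for all bounded $f$ with
$\|\nabla f\|\le\beta n$. Replacing $f$ by $sf$ and letting $s\to0$ gives
$\Var(f)\le2D\int|\nabla f|^2$. Hence $D\ge2/n^2$.

Let $n$ be even, and let $e^{-h(L)}$ now denote the least covolume of a
sublattice of rank $n/2$. Locally $h$ is the maximum of finitely many smooth
functions with gradients $\frac12-P$, where $P$ is an orthogonal projection.
So $\|\nabla h\|=1/2$.

Let $a_1,\dots,a_n$ be the Gram--Schmidt lengths of a basis of $L$. In the
coordinates given by the $\log a_i$ and the Gram--Schmidt coefficients, the
volume has density proportional to $\prod_{i<j}a_i/a_j$. The Siegel set, where
$a_i\le2a_{i+1}$ and the coefficients lie in $[-1/2,1/2]$, maps to $\cL_n$ with
bounded multiplicity. For $t>0$, consider its part on which $\log a_i$ is
within $1/10$ of $-2t/n$ for $i\le n/2$, and within $1/10$ of $2t/n$ for
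$i>n/2$. Its image has measure at least $c(n)e^{-nt}$, and $h\ge t-n$ there.
Thus $\int e^{nh}=\infty$. An inequality with $\beta=1/2$ and a finite constant
would make this integral finite, by Lemma \ref{lem:Herbst}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BE} D.~Bakry and M.~\'Emery, \emph{Diffusions hypercontractives},
S\'eminaire de Probabilit\'es XIX, Lecture Notes in Math. 1123, Springer, 1985,
177--206.

\bibitem{BGL} D.~Bakry, I.~Gentil, and M.~Ledoux, \emph{Analysis and geometry
of Markov diffusion operators}, Springer, 2014.

\bibitem{BHV} B.~Bekka, P.~de la Harpe, and A.~Valette, \emph{Kazhdan's
property (T)}, Cambridge Univ. Press, 2008.

\bibitem{BL} S.~Bobkov and M.~Ledoux, \emph{Poincar\'e's inequalities and
Talagrand's concentration phenomenon for the exponential distribution}, Probab.
Theory Related Fields \textbf{107} (1997), 383--400.

\bibitem{CSUY} S.~L.~Cacciatori, T.~Shioya, P.~Ursino, and S.~Yokota,
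\emph{Gaussian pyramid limits of high-dimensional classical groups},
arXiv:2612.03419.

\bibitem{FS} K.~Funano and T.~Shioya, \emph{Concentration, Ricci curvature, and
eigenvalues of Laplacian}, Geom. Funct. Anal. \textbf{23} (2013), 888--936.

\bibitem{Gr} M.~Gromov, \emph{Metric structures for Riemannian and
non-Riemannian spaces}, Birkh\"auser, 1999.

\bibitem{GM} M.~Gromov and V.~D.~Milman, \emph{A topological application of the
isoperimetric inequality}, Amer. J. Math. \textbf{105} (1983), 843--854.

\bibitem{Ha} R.~S.~Hamilton, \emph{A matrix Harnack estimate for the heat
equation}, Comm. Anal. Geom. \textbf{1} (1993), 113--126.

\bibitem{He} S.~Helgason, \emph{Differential geometry, Lie groups, and
symmetric spaces}, Academic Press, 1978.

\bibitem{Kl} B.~Klartag, \emph{Poisson approximation of random lattices},
preprint, available from the author's page at the Weizmann Institute.

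\bibitem{Ko} B.~Kotschwar, \emph{Hamilton's gradient estimate for the heat
kernel on complete manifolds}, Proc. Amer. Math. Soc. \textbf{135} (2007),
3013--3019.

\bibitem{Le} M.~Ledoux, \emph{The concentration of measure phenomenon}, Amer.
Math. Soc., 2001.

\bibitem{Ma} Y.~Matsushima, \emph{On the first Betti number of compact quotient
spaces of higher-dimensional symmetric spaces}, Ann. of Math. \textbf{75}
(1962), 312--330.

\bibitem{Mi} E.~Milman, \emph{On the role of convexity in isoperimetry,
spectral gap and concentration}, Invent. Math. \textbf{177} (2009), 1--43.

\bibitem{OS} R.~Ozawa and T.~Shioya, \emph{Limit formulas for metric measure
invariants and phase transition property}, Math. Z. \textbf{280} (2015),
759--782; arXiv:1402.6831.

\bibitem{Ro} C.~A.~Rogers, \emph{Mean values over the space of lattices}, Acta
Math. \textbf{94} (1955), 249--287.

\bibitem{SW} U.~Semmelmann and G.~Weingart, \emph{The Weitzenb\"ock machine},
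Compos. Math. \textbf{146} (2010), 507--540.

\bibitem{Sh} T.~Shioya, \emph{Metric measure limits of spheres and complex
projective spaces}, arXiv:1402.0611.

\bibitem{Si} C.~L.~Siegel, \emph{A mean value theorem in geometry of numbers},
Ann. of Math. \textbf{46} (1945), 340--347.

\bibitem{Ta} M.~Talagrand, \emph{A new isoperimetric inequality and the
concentration of measure phenomenon}, Geometric Aspects of Functional Analysis,
Lecture Notes in Math. 1469, Springer, 1991, 94--124.

\bibitem{Ve} R.~Vershynin, \emph{High-dimensional probability}, Cambridge Univ.
Press, 2018.

\bibitem{Yo} S.~Yokota, \emph{Radial hyperbolic measures: shell geometry,
pyramid limits, and Gaussian phase transitions}, arXiv:2607.27605.

\bibitem{Zi} R.~J.~Zimmer, \emph{Ergodic theory and semisimple groups},
Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
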